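\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.4cm,right=3.4cm,bottom=3.5cm,top=3.4cm]{geometry}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Res}{Res}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
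\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}

\title{The Bogomolov--McQuillan criterion in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective variety in characteristic $p>0$ is rationally connected if its tangent bundle is ample on a complete curve contained in the smooth locus.

We show that its rational curves interpolate general jets of any order at any number $s$ of points, with degree linear in $s$.
They can be chosen to leave a given neighbourhood of the curve at most once.

More generally, we prove these statements for the geometric generic fibre of a fibration over a curve having a section with ample normal bundle.
This extends the rational connectedness criterion of Bogomolov and McQuillan to all characteristics.
\end{abstract}

\maketitle

\tableofcontents

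\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
Since the work of Mori \cite{Mor79}, positivity of the tangent bundle has been the main source of rational curves on a projective variety $X$.
In characteristic $0$, a criterion of Bogomolov and McQuillan \cite{BM16, KST07} states that $X$ is rationally connected as soon as $T_X$ is ample on a single complete curve of the smooth locus.
Their result also applies to fibrations: if a section has ample normal bundle, then the general fibre is rationally connected.

The proof given in \cite{KST07} relies on the theorem of Graber--Harris--Starr \cite{GHS03} and on the smoothing of chains of rational curves \cite{KMM92}.
Both need free rational curves, which in characteristic $0$ are provided by generic smoothness.
In characteristic $p$ these curves may not exist, even on smooth Fano varieties \cite{WW26}.
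This leads to the following problem:

\begin{Question*}
Suppose that $T_X$ is ample on a complete curve in the smooth locus of $X$.
Is $X$ rationally connected?
Which conditions can be imposed on its rational curves?
\end{Question*}

By \emph{rationally connected} we always mean that two general points lie on an irreducible rational curve.
If the given curve is rational, then it is very free and deformation theory answers both questions.
For curves of higher genus, the closest results we know of are the following:

\begin{enumerate}
    \item In \cite{Gou16}, Gounelas raises the problem in the stronger form of separable rational connectedness and solves it for surfaces.
    In higher dimension, he shows that a smooth $X$ is uniruled, has no pluricanonical forms and has trivial Albanese variety.
    \item In \cite{JLR26a}, Jovinelly, Lehmann and Riedl use bend and break to construct large families of rational curves.
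    In \cite{JLR26b} they apply very free curves of higher genus to connect the points of a globally $F$-regular variety by \emph{chains} of rational curves.
\end{enumerate}

In this article, we answer the first question affirmatively in all dimensions and characteristics, with no assumption on the singularities of $X$.
For the second, we show that general jets of arbitrary order can be prescribed.
Our first main result reads:

\begin{theorem}\label{t-intro-abs}
Let $X \subset \bP^N_k$ be a projective variety and let $U \subset X$ be a smooth open subset.
Suppose there is a morphism $f \colon B \to U$ from a smooth projective curve such that $f^*T_U$ is ample.
Then $X$ is rationally connected.

More precisely, there is a constant $C$ with the following property.
For all $r,s \geq 1$ there is a variety $M$ parametrising morphisms $\bA^1 \to U$ of degree at most $C^r s$ such that the restriction map
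$$M \to \Hom\big(r[t_1]+\dots+r[t_s],\, U\big)$$
is dominant for general $t_1, \dots, t_s \in \bA^1$.
\end{theorem}

For $r=1$, we obtain an irreducible rational curve through any $s$ general points.
The linear growth of the degree in $s$ is optimal, and the statement for $r=2$ already fails on some unirational surfaces (Remark \ref{r-sharp}).
We do not prove that the restriction maps are separable.
Thus we settle the question above, but not its separable form considered by Gounelas.

Theorem \ref{t-intro-abs} is the case of a constant family in the following statement on generic fibres.

\begin{theorem}\label{t-intro-rel}
Let $B$ be a smooth projective curve with function field $K$ and let $W \subset \bP^N \times B$ be a closed subvariety.
Let $U \subset W$ be an open subset which is smooth over $B$, and let $\sigma \colon B \to U$ be a section such that $\sigma^*T_{U/B}$ is ample.
Then the geometric generic fibre $W_{\overline{K}}$ is rationally connected.

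More precisely, there is a constant $C$ such that for all $r,s \geq 1$ there is a $\overline{K}$-variety $M$ parametrising morphisms $\bA^1 \to U_{\overline{K}}$ of degree at most $C^r s$ for which
$$M \to \Hom\big(r[t_1]+\dots+r[t_s],\, U_{\overline{K}}\big)$$
is dominant for general $t_1, \dots, t_s \in \bA^1$.
\end{theorem}

As applications, we prove the analogue for the logarithmic tangent bundle of a pair (Corollary \ref{c-log}).
We also show that the points of $U$ over the imperfect field $k(t)$ remain Zariski dense after Weil restriction along any power of Frobenius (Corollary \ref{c-weil}).

The proof involves no deformation or smoothing of rational curves.
We use the method of weighted jets, with which Dong, Gao, Guo, Sun, Wu and Xie \cite{DGG+26} construct rational curves on varieties with non-nef canonical bundle, and which Chen and Tseng \cite{CT26} extend to complex pairs.
We take two observations from these works.
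The bundle of weighted $m$-jets along a curve has slope of order $\log m$, a phenomenon familiar from Demailly's work \cite{Dem11}, and a jet whose higher coefficients vanish is a polynomial curve.
In \emph{loc.~cit.}\ this produces one ruled surface.
Our contribution is to keep a whole family of polynomial curves whose slope is within a \emph{bounded} distance of that of the jet bundle, and to prove that any constraint on the jets of this family would lower its slope by a positive multiple of $\log m$.

The article is organised as follows.
Section \ref{s-preliminaries} contains the facts on ample bundles, families of affine lines and weighted jets that we need.
In Section \ref{s-slopes}, we bound the slope of a subvariety of the jet bundle from above in terms of its algebraically independent coordinates (Proposition \ref{p-upper}), and we construct subvarieties of large slope (Corollary \ref{c-minimal}).
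In Section \ref{s-interpolation}, we show that these subvarieties parametrise affine lines, and we compare the two bounds to prove Theorem \ref{t-intro-rel}.
In Section \ref{s-applications}, we deduce Theorem \ref{t-intro-abs} and the applications.

\section{Preliminaries}\label{s-preliminaries}

\subsection{Notations}

\begin{enumerate}
    \item A \emph{variety} is an integral separated scheme of finite type over a field. We write $\overline{K}$ for an algebraic closure of a field $K$.
    \item The letter $B$ denotes a smooth projective curve over $k$, and $K=k(B)$. A variety over $B$ is \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise.
    \item If $Y \subset \bP^N$ is locally closed, the \emph{degree} of a morphism $\bA^1 \to Y$ is the degree of the pull-back of $\cO(1)$ under its extension $\bP^1 \to \bP^N$.
    \item We regard an effective divisor $S$ on $\bA^1$ as a finite subscheme. If $Y$ is a smooth quasi-projective variety of dimension $n$ over an algebraically closed field, then $\Hom(S,Y)$ is a smooth variety of dimension $n \deg S$. Translation identifies $\Hom(r[t],Y)$ with the jet scheme $J_{r-1}Y:=\Hom(r[0],Y)$.
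    \item We set $\bN=\{0,1,2,\dots\}$ and $h_m:=\sum_{q=1}^m 1/q$. Note that $h_m>\log m$.
\end{enumerate}

\subsection{Ample vector bundles on curves}

We use ampleness only through the following statement.

\begin{lemma}\label{l-filtration}
Let $E$ be an ample vector bundle on $B$.
Then there is a finite morphism $g \colon B' \to B$ of smooth projective curves such that $g^*E$ has a filtration by subbundles whose quotients are line bundles of positive degree.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.4]{Gou16}, there are an iterate $g \colon B' \to B$ of the $k$-linear Frobenius morphism and a point $b \in B'$ such that $(g^*E)(-b)$ is globally generated.
By a dimension count, a general section of a globally generated bundle of rank at least $2$ on a curve vanishes nowhere.
The quotient bundle is again globally generated.
By induction, $(g^*E)(-b)$ has a filtration whose quotients are line bundles of non-negative degree, and we twist it by $\cO_{B'}(b)$.
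\end{proof}

\subsection{Families of affine lines}

In this subsection, $Y$ is a smooth quasi-projective variety of dimension $n$ over an algebraically closed field $\kappa$.
We fix a $\kappa$-variety $M$ and a morphism $M \times \bA^1 \to Y$.

\begin{definition}
For an effective divisor $S$ on $\bA^1$, let $\varphi(S)$ be the dimension of the image of $M \to \Hom(S,Y)$.
For $r,s \geq 1$, let $\varphi_r(s)$ be the value of $\varphi(r[t_1]+\dots+r[t_s])$ for general $(t_1,\dots,t_s) \in \bA^s$.
We set $\varphi_r(0)=0$.
\end{definition}

The dominance asserted in our main theorems is the equality $\varphi_r(s)=nrs$.
We show that its failure is visible on the jets of high order at a single point.

\begin{lemma}\label{l-defect}
Suppose that $\varphi_r(s)<nrs$.
Then for every $s' \geq s$ we have
$$\varphi(rs'[0]) \leq nrs'-(s'-s+1).$$
\end{lemma}

\begin{proof}
We first show that $\varphi(rs'[0]) \leq \varphi_r(s')$.
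The equation $\prod_j (t-t_j)^r=0$ defines a finite flat scheme $\mathcal{S}$ over $\bA^{s'}$.
Consider the morphism
$$M \times \bA^{s'} \to \Hom_{\bA^{s'}}(\mathcal{S}, Y \times \bA^{s'}).$$
The local dimension of its fibres is $\dim M-\varphi_r(s')$ at a general point of the source, and $\dim M-\varphi(rs'[0])$ at a general point of $M \times \{0\}$.
The inequality follows from the upper semicontinuity of fibre dimension.

Next, we show that the increments $\varphi_r(j)-\varphi_r(j-1)$ are non-increasing in $j$.
Let $t_1,\dots,t_{j+1}$ be independent variables and set $\kappa'=\kappa(t_1,\dots,t_{j+1})$.
Let $L_i \subset \kappa'(M)$ be the subfield generated over $\kappa'$ by the coordinates of the $(r-1)$-jet at $t_i$ of the generic member of the family.
The compositum of any $i$ of these fields has transcendence degree $\varphi_r(i)$ over $\kappa'$.
Hence
\begin{align*}
\varphi_r(j+1)-\varphi_r(j) &= \trdeg(L_1 \cdots L_{j+1}/L_1\cdots L_j) \\
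&\leq \trdeg(L_2 \cdots L_{j+1}/L_2\cdots L_j)=\varphi_r(j)-\varphi_r(j-1).
\end{align*}
The first increment is at most $nr$.
As $\varphi_r(s) \leq nrs-1$, the $s$-th increment and all the later ones are at most $nr-1$.
Therefore $\varphi_r(s') \leq nrs'-(s'-s+1)$.
\end{proof}

\subsection{Weighted jets}\label{ss-jets}

We recall the construction of \cite[Section 2]{CT26}, which does not depend on the characteristic.
Let $V \to B$ be a smooth quasi-projective morphism of relative dimension $n+1$ with a section $v$, and let $G:=v^*T_{V/B}$.
Fix $m \geq 1$.
A \emph{based $m$-jet} over a $B$-scheme $T$ is a $B$-morphism $T \times \Spec k[t]/(t^{m+1}) \to V$ whose restriction to $t=0$ is induced by $v$.

Locally on $B$, there are \'etale coordinates $z_0,\dots,z_n$ on $V$ over $B$ near the section, which vanish along $v$.
A based jet is then uniquely described by arbitrary expansions $z_i(t)=\sum_{q=1}^m z_{i,q}t^q$.
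Hence based jets are represented by $\Spec_B \cA$, where locally
$$\cA=\cO_B[z_{i,q} \mid 0 \leq i \leq n,\ 1 \leq q \leq m].$$
Rescaling $t$ defines a grading $\cA=\bigoplus_{\ell \geq 0} \cA_\ell$, for which $z_{i,q}$ has \emph{weight} $q$.
If $z'_0,\dots,z'_n$ are other coordinates and $dz'_i=\sum_j g_{ij}\,dz_j$ along $v$, then
\begin{equation}\label{e-change}
z'_{i,q}=\sum_j g_{ij}z_{j,q}+P_{i,q},
\end{equation}
where $P_{i,q}$ is an $\cO_B$-linear combination of monomials of weight $q$ and of degree at least $2$.

If $A$ is a line bundle on $B$ and $x$ is a section of its pull-back to $V$, we can expand $x$ along the universal jet.
The coefficient of $t^q$ is a global section $x_q \in H^0(B, \cA_q \otimes A)$.

\section{Bounds on the slopes of families of jets}\label{s-slopes}

We keep the notation of Section \ref{ss-jets}.
We assume that $G$ has a filtration by subbundles
$$0=G_{-1} \subset G_0 \subset \dots \subset G_n=G$$
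such that $G_i/G_{i-1}$ is a line bundle of degree $\mu_i$, and we set $\delta:=\deg G=\sum_i \mu_i$.
We call the coordinates \emph{adapted} if $dz_i$ vanishes on $G_{i-1}$ for every $i$.
Adapted coordinates exist near every point of $B$, and we fix one such system over the generic point.

Let $\mathbf{P}:=\Proj_B \cA$.
It is a projective variety of dimension $(n+1)m$.
Choose an integer $\ell_0>0$, divisible by $1,\dots,m$, such that $\bigoplus_j \cA_{j\ell_0}$ is generated by $\cA_{\ell_0}$.
Then $\cO_{\mathbf{P}}(\ell_0)$ is a line bundle which is ample over $B$.
We set $\xi:=\frac{1}{\ell_0}c_1(\cO_{\mathbf{P}}(\ell_0))$ and we denote by $F$ the class of a fibre of $\mathbf{P} \to B$.

\begin{definition}
Let $Z \subset \mathbf{P}$ be a horizontal closed subvariety of dimension $d$.
Its \emph{slope} is
$$\lambda(Z):=-\frac{\xi^d \cdot Z}{\xi^{d-1}\cdot F \cdot Z}.$$
We denote by $\cR_Z$ the quotient of $\cA$ by the homogeneous prime ideal of $Z$, and by $\cR_Z^{\nu}$ its normalisation.
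\end{definition}

The denominator is positive because $\xi$ is ample over $B$.
Both $\cR_Z$ and $\cR_Z^\nu$ are graded, and their graded pieces are vector bundles on $B$.
For large multiples $\ell$ of $\ell_0$, relative Serre vanishing gives $\chi(B,\cR_{Z,\ell})=\chi(Z,\cO_Z(\ell))$.
By asymptotic Riemann--Roch on $Z$ and on its generic fibre, we obtain
$$\rk \cR_{Z,\ell}=\frac{\xi^{d-1}\cdot F\cdot Z}{(d-1)!}\,\ell^{d-1}+o(\ell^{d-1}), \qquad \deg \cR_{Z,\ell}=\frac{\xi^{d}\cdot Z}{d!}\,\ell^{d}+o(\ell^{d}).$$
Thus, with $\ell$ running through the multiples of $\ell_0$,
\begin{equation}\label{e-limit}
\lambda(Z)=\lim_{\ell \to \infty} \frac{-d \cdot \deg \cR_{Z,\ell}}{\ell \cdot \rk \cR_{Z,\ell}}.
\end{equation}

\subsection{An upper bound}

We show that a subvariety of large slope has many algebraically independent coordinates of small weight.
The argument is a degeneration to a monomial ideal, as in the computation of Chow weights in \cite{Mum77}.

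\begin{proposition}\label{p-upper}
Let $Z \subset \mathbf{P}$ be a horizontal closed subvariety.
Then there is a subset $I \subset \{0,\dots,n\} \times \{1,\dots,m\}$ such that
\begin{enumerate}
    \item the elements $z_{i,q}$ with $(i,q) \in I$ are algebraically independent over $K$ in $\cR_Z \otimes K$;
    \item $\lambda(Z) \leq \sum_{(i,q) \in I} \mu_i/q$.
\end{enumerate}
Moreover, $\lambda(\mathbf{P})=\delta h_m$.
\end{proposition}

\begin{proof}
Let $d=\dim Z$ and write $\cR=\cR_Z=\cA/\mathfrak{p}$.
Then $\cR \otimes K$ has transcendence degree $d$ over $K$.

Fix a total order $\prec$ on the monomials in the $z_{i,q}$ which is compatible with multiplication, which refines the order by degree, and for which $z_{i,q} \prec z_{j,q}$ if $i<j$.
A suitable degree-lexicographic order will do.
For two adapted systems of coordinates, we have $g_{ij}=0$ for $j<i$.
By \eqref{e-change}, every monomial therefore transforms as
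$$z'^{\alpha}=\Big(\prod_{i,q} g_{ii}^{\alpha_{i,q}}\Big)z^\alpha+(\text{a combination of monomials} \succ z^\alpha).$$
Hence the monomials of weight $\ell$ which are $\succeq z^\alpha$ span a subbundle of $\cA_\ell$ that is independent of the adapted coordinates.
These subbundles form a filtration of $\cA_\ell$ on all of $B$.
As $dz_i$ generates $(G_i/G_{i-1})^{\vee}$, the graded piece corresponding to $z^\alpha$ is a line bundle of degree $-\mu(\alpha)$, where $\mu(\alpha):=\sum_{i,q} \mu_i\alpha_{i,q}$.

We say that $\alpha$ is \emph{standard} if $z^\alpha$ is not the smallest monomial of any non-zero weighted homogeneous element of $\mathfrak{p} \otimes K$.
The non-standard monomials span a monomial ideal.
Consider the filtration induced on $\cR_\ell$.
Its graded piece corresponding to $\alpha$ is a quotient of the line bundle above.
It is this line bundle if $\alpha$ is standard, and a torsion sheaf otherwise.
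Denoting by $\Sigma_\ell$ the set of standard exponents of weight $\ell$, we deduce
\begin{equation}\label{e-standard}
\rk \cR_\ell=\#\Sigma_\ell, \qquad -\deg \cR_\ell \leq \sum_{\alpha \in \Sigma_\ell} \mu(\alpha).
\end{equation}

The set of standard exponents is a finite disjoint union of sets of the form $\beta+\bN^I$.
Indeed, choose $b$ larger than all the exponents in a finite set of monomial generators of the ideal.
Whether $\alpha$ is standard then depends only on the integers $\min(\alpha_{i,q},b)$.
For each $I$ which occurs, all monomials in the variables indexed by $I$ are standard, since they divide standard monomials.
As $\mathfrak{p}$ is homogeneous, these variables are algebraically independent in $\cR \otimes K$.
In particular $\#I \leq d$.

Let $\ell$ tend to infinity through the multiples of $\ell_0$.
The pieces with $\#I<d$ contain $o(\ell^{d-1})$ exponents of weight $\ell$, each with $\mu(\alpha)=O(\ell)$.
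Thus they do not contribute to the limit \eqref{e-limit}.
Suppose $\#I=d$.
If the greatest common divisor of the weights in $I$ does not divide the weight of $\beta$, then $\beta+\bN^I$ contains no exponent of weight $\ell$.
Otherwise, the vectors $(\alpha-\beta)/\ell$, for $\alpha \in \beta+\bN^I$ of weight $\ell$, equidistribute in the simplex
$$\Big\{y \in \mathbb{R}_{\geq 0}^I \ \Big|\ \sum q\,y_{i,q}=1\Big\}.$$
Its barycentre has coordinates $1/(dq)$.
The average of $\mu(\alpha)$ on this piece is therefore
$$\frac{\ell}{d}\sum_{(i,q)\in I} \frac{\mu_i}{q}+o(\ell).$$
By \eqref{e-limit} and \eqref{e-standard}, the slope $\lambda(Z)$ is at most the largest of the sums $\sum_I \mu_i/q$ which occur.

If $Z=\mathbf{P}$, every exponent is standard and equality holds in \eqref{e-standard}.
The same computation then gives $\lambda(\mathbf{P})=\sum_{i,q}\mu_i/q=\delta h_m$, as in \cite[Section 2]{CT26}.
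\end{proof}

\subsection{A lower bound}

We now estimate the loss of slope when we cut by a divisor.
This is the elementary half of Zhang's theorem on successive minima \cite{Zha95}, in a form which keeps track of the subvariety.

\begin{lemma}\label{l-cut}
Let $Z \subset \mathbf{P}$ be a horizontal closed subvariety of dimension $d$, and let $\theta>0$.
Suppose that $H^0(B,\cR^\nu_{Z,\ell}\otimes L) \neq 0$ for some $\ell \geq 1$ and some line bundle $L$ with $\deg L \leq \theta\ell$. Then
\begin{enumerate}
    \item if $d=1$, we have $\lambda(Z) \leq \theta$;
    \item if $d \geq 2$, there is a horizontal closed subvariety $Z' \subset Z$ of dimension $d-1$ with $\lambda(Z') \geq \lambda(Z)-\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a non-zero section.
Then $u^{\ell_0}$ is a non-zero rational section of $\cO_Z(\ell\ell_0) \otimes L^{\ell_0}$ which is integral over the local rings of $Z$.
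It is therefore regular on the normalisation of $Z$.
Pushing forward its divisor and dividing by $\ell\ell_0$, we obtain an effective $\mathbb{Q}$-cycle $D$ of dimension $d-1$ on $Z$ with
$$D \equiv (\xi+\theta' F)\cdot Z, \qquad \theta':=\frac{\deg L}{\ell} \leq \theta.$$
Set $w:=\xi^{d-1}\cdot F\cdot Z>0$, so that $\xi^{d-1} \cdot D=(\theta'-\lambda(Z))w$.
If $d=1$, this is the degree of an effective zero-cycle, which proves (1).

Suppose $d \geq 2$.
Write $D=\sum_j c_jZ_j+D_{v}$, where $c_j>0$, the $Z_j$ are horizontal and $D_v$ is vertical and effective.
Let $w_j:=\xi^{d-2}\cdot F\cdot Z_j$.
As $F^2=0$ and $F\cdot D_v=0$, we have $\sum_j c_jw_j=w$.
In particular, there is at least one horizontal component.
As $\xi$ is ample over $B$, we have $\xi^{d-1}\cdot D_v \geq 0$, and thus
$$\sum_j c_jw_j\lambda(Z_j) \geq -\xi^{d-1}\cdot D=(\lambda(Z)-\theta')w.$$
Hence $\lambda(Z_j) \geq \lambda(Z)-\theta$ for some $j$.
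\end{proof}

\begin{corollary}\label{c-minimal}
Let $\theta>0$ and suppose that $\delta h_m>(n+1)m\theta$.
Then there is a horizontal closed subvariety $Z \subset \mathbf{P}$ such that
\begin{enumerate}
    \item $\lambda(Z) \geq \delta h_m-(n+1)m\theta$;
    \item $H^0(B,\cR^\nu_{Z,\ell}\otimes L)=0$ for all $\ell \geq 1$ and all line bundles $L$ with $\deg L \leq \theta\ell$.
\end{enumerate}
\end{corollary}

\begin{proof}
We start with $\mathbf{P}$, which has dimension $(n+1)m$ and slope $\delta h_m$, and we apply Lemma \ref{l-cut} as long as (2) fails.
A subvariety of dimension $d$ reached in this way has slope at least
$$\delta h_m-\big((n+1)m-d\big)\theta>d\theta.$$
In particular, if we reach $d=1$, then (2) holds by the first part of Lemma \ref{l-cut}.
So the process ends with a subvariety satisfying both conditions.
\end{proof}

\section{Affine lines and interpolation of jets}\label{s-interpolation}

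In this section we prove Theorem \ref{t-intro-rel}.
Let $W$, $U$ and $\sigma$ be as in its statement and let $n$ be the rank of $E:=\sigma^*T_{U/B}$.
We can assume $n \geq 1$.
The $K$-variety $U_K$ is smooth and has a rational point, so $Y:=U_{\overline{K}}$ is a smooth variety.
It is dense in $W_{\overline{K}}$.

A finite base change does not affect the geometric generic fibre.
By Lemma \ref{l-filtration}, we can thus assume that $E$ has a filtration whose quotients are line bundles of degrees $\mu_1,\dots,\mu_n \geq 1$.

\subsection{The affine cone}

Let $A:=\sigma^*\cO_{\bP^N}(1)$.
The complement of the zero section in $\Tot(A^{\oplus(N+1)})$ is a $\Gm$-torsor over $\bP^N \times B$.
Let $\widehat{W} \subset \Tot(A^{\oplus (N+1)})$ be the closed cone over $W$, and let $V \subset \widehat{W}$ be the open subset of non-zero vectors lying over $U$.
Then $V$ is smooth over $B$ of relative dimension $n+1$.
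It carries tautological sections $x_0,\dots,x_N$ of the pull-back of $A$.

The homogeneous coordinates of $\sigma$ define a section $v \colon B \to V$, and $G=v^*T_{V/B}$ is an extension
$$0 \to \cO_B \to G \to E \to 0.$$
We are therefore in the setting of Section \ref{s-slopes}, with $G_0=\cO_B$, $\mu_0=0$ and $\delta=\deg E \geq 1$.
We choose the adapted coordinates over the generic point so that $z_1,\dots,z_n$ are pulled back from $U$.

Choose $\Delta \geq 1$ such that $W_K \subset \bP^N_K$ is defined by forms of degree at most $\Delta$, and set
$$a:=\max(1,\deg A), \qquad c:=(n+1)\Delta a.$$
Let $e \geq 1$ be an integer, and put
$$m:=\Delta e, \qquad \theta:=a/e.$$
The essential point is that $(n+1)m\theta=c$ does not depend on $e$.
If $\log m>c$, then $\delta h_m>c$, and Corollary \ref{c-minimal} gives a subvariety $Z \subset \mathbf{P}$.
We write $\cR=\cR_Z$, we let $\cC:=\Spec_B \cR$, and we denote the function field of $\cC$ by $\Omega$.

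\subsection{Construction of affine lines}

We show that the generic jet of $\cC$ is the jet of an affine line in $U$.

\begin{proposition}\label{p-lines}
There is a $K$-morphism $\gamma \colon \bA^1_\Omega \to U_K$, given by polynomials of degree at most $e$, whose $m$-jet at $0$ is the image in $U$ of the universal jet over $\Omega$.
\end{proposition}

\begin{proof}
Let $x_{j,q} \in H^0(B,\cR_q \otimes A)$ be the coefficients of $x_j$ along the universal jet, for $0 \leq q \leq m$.
If $q>e$, then $\deg A \leq \theta q$, and thus $x_{j,q}=0$ by Corollary \ref{c-minimal}.
The polynomials
$$x_j(t):=\sum_{q=0}^{e} x_{j,q}t^q$$
therefore define a $B$-morphism $\Phi \colon \cC \times \bA^1 \to \Tot(A^{\oplus(N+1)})$ which agrees with the universal jet modulo $t^{m+1}$.

Let $g$ be one of the forms of degree at most $\Delta$ defining $W_K$.
After trivialising $A$ over $K$, the polynomial $g(x_0(t),\dots,x_N(t))$ has degree at most $\Delta e=m$ and is divisible by $t^{m+1}$.
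Hence it vanishes.
As $\cC \times \bA^1$ is integral and horizontal, $\Phi$ takes values in $\widehat{W}$.

Let $\Gamma:=\Phi^{-1}(\widehat{W}\setminus V)$.
It remains to show that $\Gamma$ does not dominate $\cC$, since we can then take for $\gamma$ the composition of $\Phi$ with $V \to U$.
The closed subset $\Gamma$ is disjoint from $\cC \times \{0\}$.
It is stable under the action $\zeta \cdot (y,t)=(\zeta \cdot y,\zeta^{-1}t)$ of $\Gm$, because $\Phi$ is invariant.

Suppose by contradiction that an irreducible component $\Gamma_0$ of $\Gamma$ dominates $\cC$.
Its closure in $\cC \times \bP^1$ is proper over $\cC$ and is contained in the affine chart $t \neq 0$, so it is finite over $\cC$.
Thus the non-zero function $t^{-1}$ on $\Gamma_0$ is integral over $\cR$ above every affine open subset of $B$.
Let
$$T^\ell+u_1T^{\ell-1}+\dots+u_\ell$$
be its minimal polynomial over $\Omega$.
Its coefficients are global sections of $\cR^\nu$, and $u_\ell \neq 0$.
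As $\Gm$ is connected, it preserves $\Gamma_0$, and the function $t^{-1}$ has weight $1$.
By uniqueness of the minimal polynomial, $u_\ell$ is homogeneous of weight $\ell \geq 1$.
This contradicts Corollary \ref{c-minimal} for $L=\cO_B$.
\end{proof}

\subsection{Interpolation}

Let $M$ be a dense open subset of an irreducible component of $\cC \times_B \Spec \overline{K}$, with its reduced structure.
Its function field contains $\Omega$.
After shrinking $M$, Proposition \ref{p-lines} gives a family $M \times \bA^1 \to Y$ of morphisms of degree at most $e$.
We use the functions $\varphi$ and $\varphi_r$ associated to this family.

\begin{proposition}\label{p-interpolation}
Let $r,s \geq 1$ and suppose that $m>r(s+n)\exp(cr)$.
Then $\varphi_r(s)=nrs$.
\end{proposition}

\begin{proof}
The hypothesis implies $\log m>c$, so $Z$ and $M$ are defined.
Let $I$ be the set given by Proposition \ref{p-upper} for $Z$.
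We call a pair $(i,q)$ \emph{missing} if $1 \leq i \leq n$, $1 \leq q \leq m$ and $(i,q) \notin I$.
Comparing Proposition \ref{p-upper} with Corollary \ref{c-minimal}, we find
$$\sum_{(i,q) \in I}\frac{\mu_i}{q} \geq \lambda(Z) \geq \delta h_m-c.$$
The sum of $\mu_i/q$ over all pairs is $\delta h_m$.
As $\mu_0=0$ and $\mu_i \geq 1$ for $i \geq 1$, we deduce
\begin{equation}\label{e-missing}
\sum_{(i,q) \text{ missing}} \frac{1}{q} \leq c.
\end{equation}

Suppose by contradiction that $\varphi_r(s)<nrs$, and let $s'$ be an integer with $s+n \leq s' \leq m/r$.
For $1 \leq i \leq n$ and $1 \leq q<rs'$, the function $z_{i,q}$ is a Taylor coefficient of $z_i \circ \gamma$ at $0$.
It is therefore pulled back from the image of $M$ in $\Hom(rs'[0],Y)$.
Among these $n(rs'-1)$ functions, those indexed by $I$ are algebraically independent over $K$, and hence over $\overline{K}$.
By Lemma \ref{l-defect}, we obtain
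$$n(rs'-1)-\#\{(i,q) \text{ missing} \mid q<rs'\} \leq \varphi(rs'[0]) \leq nrs'-(s'-s+1).$$
Thus at least $s'-s-n+1$ missing pairs satisfy $q<rs'$.

List the missing pairs by increasing $q$.
We have shown that the pair in position $s'-s-n+1$ exists and has $q<rs'$.
Summing over $s'$ gives
$$\sum_{(i,q) \text{ missing}} \frac{1}{q} \geq \sum_{s'=s+n}^{\lfloor m/r \rfloor}\frac{1}{rs'} \geq \frac{1}{r}\log\frac{m}{r(s+n)}>c,$$
which contradicts \eqref{e-missing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-intro-rel}]
Given $r$ and $s$, take $e=\lfloor r(s+n)\exp(cr)\rfloor+1$.
Then Proposition \ref{p-interpolation} applies, and
$$e \leq 2r(n+1)s\exp(cr) \leq C^rs \qquad \text{for } C:=2(n+1)\exp(c).$$
The target of the restriction map is irreducible of dimension $nrs$, so this map is dominant.
For $r=1$ and $s=2$, we find that two general points of $W_{\overline{K}}$ lie on an irreducible rational curve.
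\end{proof}

\section{On varieties with a very free curve of arbitrary genus}\label{s-applications}

\subsection{The absolute case}

We apply Theorem \ref{t-intro-rel} to the graph of the curve.

\begin{proof}[Proof of Theorem \ref{t-intro-abs}]
The graph of $f$ is a section of $U \times B \to B$ with ample normal bundle $f^*T_U$.
Theorem \ref{t-intro-rel}, applied to $X \times B$, gives a family of morphisms $\bA^1 \to U$ parametrised by a $\overline{K}$-variety.
This family is defined over a finite extension of $K$.
It therefore spreads out to a family parametrised by a $k$-variety, with the same bound on the degree.
Coordinates of jets which are algebraically independent over $\overline{K}(t_1,\dots,t_s)$ are also algebraically independent over $k(t_1,\dots,t_s)$.
Hence the restriction map of the new family is dominant.
\end{proof}

At the price of increasing the degree, the points $t_j$ can be chosen freely.

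\begin{corollary}\label{c-any-S}
In the setting of Theorem \ref{t-intro-abs}, let $S \subset \bA^1$ be any finite subscheme.
Then a general morphism $S \to U$ extends to a morphism $\bA^1 \to U$.
\end{corollary}

\begin{proof}
As $U$ is smooth, we can enlarge $S$ and assume that $S=r[b_1]+\dots+r[b_s]$ with distinct $b_j$.
Let $M$ and $t_1,\dots,t_s$ be as in Theorem \ref{t-intro-abs}.
Choose a polynomial $\psi$ with $\psi(t) \equiv t_j+(t-b_j)$ modulo $(t-b_j)^r$ for every $j$.
Then $\psi$ maps $S$ isomorphically onto $r[t_1]+\dots+r[t_s]$, and we compose the members of $M$ with $\psi$.
\end{proof}

\begin{remark}\label{r-sharp}
Morphisms $\bP^1 \to \bP^N$ of degree at most $e$ depend on fewer than $(N+1)(e+1)$ parameters.
Hence, if $\dim X>0$, the degree in Theorem \ref{t-intro-abs} must grow at least linearly in $s$.

Interpolation of jets does not follow from rational connectedness, or even from unirationality.
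A global $1$-form on a smooth projective variety vanishes on the tangent vectors of all rational curves.
If such a form is non-zero, the conclusion of Theorem \ref{t-intro-abs} therefore fails for $r=2$ and $s=1$.
Classical Enriques surfaces in characteristic $2$ are unirational \cite{Bla82}, and their non-trivial $2$-torsion line bundle yields such a form.
\end{remark}

\subsection{Logarithmic pairs}

Theorem \ref{t-intro-rel} also covers curves which meet the boundary.
To see this, we use the auxiliary family of Chen and Tseng \cite[Section 3]{CT26}.

\begin{corollary}\label{c-log}
Let $X \subset \bP^N_k$ be a smooth projective variety and let $D=\sum_i D_i$ be a reduced simple normal crossing divisor.
Let $f \colon B \to X$ be a morphism such that $f(B) \not\subset D$ and $f^*T_X(-\log D)$ is ample.
Then the conclusion of Theorem \ref{t-intro-abs} holds for $U=X \setminus D$.
In particular, any $s$ general points of $X \setminus D$ lie on the image of a morphism $\bA^1 \to X \setminus D$.
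\end{corollary}

\begin{proof}
Let $d_i$ be the canonical section of $\cO_X(D_i)$.
Let $U' \to X \times B$ be the scheme whose fibre over $(x,b)$ parametrises the tuples of isomorphisms $\cO_X(D_i)|_{f(b)} \to \cO_X(D_i)|_x$ which send $d_i(f(b))$ to $d_i(x)$.
In local trivialisations, $U'$ is given by the equations
$$d_i(x)=u_i\,d_i(f(b)), \qquad u_i \in \Gm.$$
At a point where $d_i(x) \neq 0$, the $i$-th equation determines $u_i$.
The remaining $d_i$ are part of a system of coordinates on $X$.
Hence $U'$ is smooth over $B$, and its generic fibre is $(X \setminus D)_K$.

The morphism $f$ and the identity isomorphisms define a section $\sigma$ of $U'$.
The bundle $\sigma^*T_{U'/B}$ consists of the tuples $(\partial,(\dot{u}_i)_i)$ with $\partial \in f^*T_X$ and $\partial(d_i)=\dot{u}_i\,f^*d_i$, so it is $f^*T_X(-\log D)$.
Choose a projective compactification $W$ of $U'$ over $X \times B$ and apply Theorem \ref{t-intro-rel}.
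Degrees on $X$ are bounded by a constant multiple of degrees on $W$, and we conclude as in the proof of Theorem \ref{t-intro-abs}.
\end{proof}

\subsection{Points over the imperfect field $k(t)$}

Let $q$ be a power of $p$.
The $k(t)$-points of $U$ are the $k(t^q)$-points of the Weil restriction $\Res_{k(t)/k(t^q)}U_{k(t)}$, which has dimension $q \dim U$.
Density in this larger variety means that these points satisfy no common equation in their Hasse derivatives of order less than $q$.

\begin{corollary}\label{c-weil}
Let $U$ be as in Theorem \ref{t-intro-abs} or Corollary \ref{c-log}.
Then $U(k[t])$ is Zariski dense in $\Res_{k(t)/k(t^q)}U_{k(t)}$ for every power $q$ of $p$.
\end{corollary}

\begin{proof}
We have $k(t) \otimes_{k(t^q)} k(t) \simeq k(t)[\varepsilon]/(\varepsilon^q)$.
After base change to $k(t)$, the Weil restriction thus becomes $(J_{q-1}U)_{k(t)}$, and a point $\gamma(t)$ corresponds to the jet $\gamma(t+\varepsilon)$.
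Let $M$ be the family obtained for $r=q$ and $s=1$.
Then $M_{k(t)} \to (J_{q-1}U)_{k(t)}$ is dominant, and $M(k)$ is dense in $M_{k(t)}$.
\end{proof}

\begin{remark}
In characteristic $0$, a dominant two-point evaluation map is generically smooth, which yields a very free rational curve on a resolution of $X$.
Proposition \ref{p-upper} detects only the algebraic independence of the coordinates $z_{i,q}$, and not the linear independence of their differentials.
This is why our argument does not decide whether $X$ is separably rationally connected.
\end{remark}

\end{document}
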